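# Entropy dissipation concentrates on shocks, and regularity beyond velocity averaging

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded entropy solutions of genuinely nonlinear scalar conservation laws with smooth flux in $d$ space dimensions. For $d\le4$ we prove the concentration conjecture of De Lellis, Otto and Westdickenberg: all entropy is dissipated on the jump set. For every $d$ we prove that the dissipation is carried by a set of codimension one. For Burgers-type fluxes in every dimension we prove Sobolev regularity strictly above $1/(d+2)$, which is the limit of velocity averaging with a measure source.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, $F\in C^{n+1}(\mathbb R;\mathbb R^n)$ and $A=F'$. A function $u\in L^\infty(\Omega)$ is an *entropy solution* if $\operatorname{div}F(u)=0$ and
$$\mu_v:=-\operatorname{div}\big(1_{\{u>v\}}(F(u)-F(v))\big)\ge0\qquad\text{for all }v\in\mathbb R .$$
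An evolution equation in $d$ space dimensions is the case $n=d+1$, $F_1(u)=u$. The function $f(z,v)=1_{\{u(z)>v\}}$ solves the kinetic equation of Lions, Perthame and Tadmor [LPT]:
$$A(v)\cdot\nabla_zf=\partial_vm,\qquad m=\mu_v\otimes dv.\tag{1}$$
The dissipation measure and the jump set are
$$\mu=\int\mu_v\,dv,\qquad \mathcal J=\Big\{z:\limsup_{r\to0}r^{1-n}\mu(B_r(z))>0\Big\}.$$

Velocity averaging extracts compactness or regularity from (1) using only a bound on the source. This is also how the general framework of Lazar and Mitrović [LM], our starting point, is applied to entropy solutions. We ask what the source actually looks like, and whether its structure gives more regularity than averaging can.

Fix a compact interval $K$ whose interior contains the essential range of $u$. Put $W=\det(F',\dots,F^{(n)})$. Our hypotheses are:

* **(H1)** For some $\alpha\in(0,1]$, $\ |\{v\in K:|\xi\cdot A(v)|\le\varepsilon\}|\le C\varepsilon^\alpha$ for all $|\xi|=1$ and $\varepsilon>0$.
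* **(H2)** $W\ne0$ a.e. on $K$.

(H1) is the standard non-degeneracy condition. For $F\in C^\infty$ it implies (H2). Indeed, no $\xi\cdot A$ can vanish to infinite order, so at each point these functions have a basis with distinct finite vanishing orders. Their Wronskian therefore has isolated zeros.

### Previous results

*Concentration.* De Lellis, Otto and Westdickenberg [DOW] proved that $\mathcal J$ is $(n-1)$-rectifiable and that $u$ has strong traces $u^\pm$ at $\mathcal H^{n-1}$-a.e. point of $\mathcal J$. They left open whether $\mu(\Omega\setminus\mathcal J)=0$, as holds for BV solutions. This is known in one space dimension (De Lellis–Rivière [DR], Bianchini–Marconi [BM]). In higher dimensions, Silvestre [S] proved that $\mu$ vanishes outside the *closure* of $\mathcal J$, which can be all of $\Omega$. We will use another theorem from his paper:

> **Theorem** [S]. Under (H1), $\operatorname{ess\,osc}_{B_r(z)}u\to0$ as $r\to0$ for every $z\notin\mathcal J$.

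*Regularity.* The conjecture of [LPT] is that $u\in W^{s,1}_{\rm loc}$ for all $s<\alpha$. If $W\ne0$ on $K$, then $\alpha=1/d$. The model case is the multidimensional Burgers equation $\partial_tu+\sum_{j=1}^d u^j\partial_ju=0$. For it, [LPT] gives $s<1/(2d+1)$. Tadmor and Tao [TT] reach $s<\alpha/(2\alpha+1)=1/(d+2)$ under an additional condition on the symbol; see also [GL]. Jabin [J] reaches $s<\alpha$ conditionally on an Oleinik-type bound.

No estimate based only on the mass of $m$ can pass $1/(d+2)=1/(n+1)$ (for $d=1$ see [DW]). To see this, take a unit vector orthogonal to $F'(0),\dots,F^{(n-2)}(0)$ and $F(h)-F(0)$. Let $u$ alternate between $0$ and $h$ on slabs of width $h^{n+1}$ with this normal. Then (1) holds with a signed $m$ of locally bounded mass, while the $W^{s,1}$ seminorm is of order $h^{1-(n+1)s}$.

### New results

Throughout, $u$ is a bounded entropy solution.

**Theorem 1.** *Assume (H1), (H2) and $n\le5$. Then $\mu(\Omega\setminus\mathcal J)=0$. Consequently, for every $\eta\in C^2$ and $q'=\eta'A$,*
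$$\operatorname{div}q(u)=(q(u^+)-q(u^-))\cdot\nu\;\mathcal H^{n-1}|_{\mathcal J},$$
*where $\nu$ is the unit normal pointing to the side of $u^+$.*

**Theorem 2.** *Assume (H1) and (H2), with $n$ arbitrary. Then $\mu$ is concentrated on a Borel set of Hausdorff dimension at most $n-1$. In particular, $\mu$ is singular with respect to Lebesgue measure.*

**Theorem 3.** *For every $n$ there is $s_*>1/(n+1)$ such that, if $W\ne0$ on $K$, then $u\in W^{s,1}_{\rm loc}(\Omega)$ for all $s<s_*$.*

To my knowledge, all three are new for $d\ge2$. The dimension in Theorem 2 is optimal, because $\mu\ll\mathcal H^{n-1}$. I do not prove Theorem 1 for $d\ge5$, and Theorem 3 does not reach the conjectured exponent $1/d$.

**Idea of the proof.** We zoom in on a random point of $\mu_{v_*}$ and follow the local dissipation as a function of the level $v$. Suitably normalized, this profile is a supermartingale. The $L^1$ contraction identity forces $u$ nearly to avoid the levels where the profile is positive. On an interval of avoided levels, the profile is nearly a nonnegative polynomial of degree $n$. The interval can therefore shrink substantially only at double zeros, and a nonzero polynomial of degree at most five cannot have three of them.

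## 2. Preliminaries

All statements are local, so we take $\Omega=B_4$ and prove them in $B_1$. For $\phi\in C_c^\infty$, the function $M(v)=\int\phi\,d\mu_v$ is Lipschitz, vanishes outside $K$, and by (1) satisfies
$$M'(v)=-A(v)\cdot\int f\,\nabla\phi\,dz=A(v)\cdot\int(1-f)\nabla\phi\,dz.\tag{2}$$
In particular $\sup_v\mu_v(B_3)\le C$. We write $\Delta_r$ for a smooth Littlewood–Paley projection to frequencies $|\xi|\sim1/r$.

The first lemma is a form of the classical averaging lemma [DLM].

**Lemma 4.** *Let $A\in C^1(K)$ satisfy (H1). Let $0\le g\le1$ and measures $m_0,m_1$ be compactly supported in $\mathbb R^n\times\operatorname{int}K$, with $A\cdot\nabla g=m_0+\partial_vm_1$. There is $s=s(n,\alpha)\in(0,\frac12)$ such that $\rho=\int g\,dv$ satisfies*
$$\|\rho\|_{H^s}^2\le CE,\qquad E=\|g\|_1+\|m_0\|+\|m_1\|.$$

*Proof.* Take $\psi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Split $\Delta_r\rho=\rho^0+\rho^1$ by inserting $\psi_0(r\xi\cdot A/\varepsilon)$ and its complement in $\int\hat g\,dv$. By Cauchy–Schwarz and (H1), $\|\rho^0\|_2^2\le C\varepsilon^\alpha E$.

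In $\rho^1$, divide the equation by $i\xi\cdot A$ and integrate by parts in $v$. The resulting multipliers have the form $r\,b(r\xi,v)$, with $b(\cdot,v)$ supported in a fixed annulus and $\|b(\cdot,v)\|_{C^{n+1}}\le C\varepsilon^{-n-3}$. Hence $\|\rho^1\|_1\le Cr\varepsilon^{-n-3}E$. Since $\|\Delta_r\rho\|_\infty\le C$,
$$\|\Delta_r\rho\|_2^2\le\|\Delta_r\rho\|_2\|\rho^0\|_2+C\|\rho^1\|_1.$$
Taking $\varepsilon=r^{1/(n+4)}$ gives $\|\Delta_r\rho\|_2^2\le Cr^{\alpha/(n+4)}E$ for $r\le1$. Also $\|\rho\|_2^2\le CE$. ∎

We apply this to $g=\chi(z)\psi(v)f$ with cutoffs $\chi,\psi$, for which
$$m_1=\chi\psi m,\qquad m_0=\psi fA\cdot\nabla\chi-\chi\psi'm.\tag{3}$$
The same applies to $1-f$, with $-m$ in place of $m$. In particular $u\in H^s_{\rm loc}$. We fix this $s$ from now on.

The next lemma comes from the identity behind Perthame's kinetic proof of Kruzhkov's contraction theorem [P]. It is essential that the constant does not depend on the shape of the mollifier.

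**Lemma 5.** *If $\varphi$ is a smooth probability density supported in $B_t$, $t\le1/8$, and $m^\varphi(z,v)=\mu_v*\varphi(z)$, then*
$$\int_{B_3}\int m^\varphi\big(z,u(z-y)\big)\varphi(y)\,dy\,dz\le Ct^s.$$

*Proof.* Put $f^\varphi=f*\varphi$. Since $A\cdot\nabla f^\varphi=\partial_vm^\varphi$,
$$\operatorname{div}\int Af^\varphi(1-f^\varphi)\,dv=\int(1-2f^\varphi)\,\partial_vm^\varphi\,dv=-2\int m^\varphi(z,u(z-y))\varphi(y)\,dy.$$
Moreover,
$$\int f^\varphi(1-f^\varphi)\,dv=\iint\big(u(z-y)-u(z-y')\big)_+\varphi(y)\varphi(y')\,dy\,dy',$$
which has $L^1(B_{7/2})$ norm at most $Ct^s$. Test with a nonnegative cutoff supported in $B_{7/2}$ and equal to $1$ on $B_3$. ∎

### Normalized fluxes

Call a flux $G$ *normalized* if it is within $\varepsilon_n$ of $(v,v^2,\dots,v^n)$ in $C^n([-1,1])$, where $\varepsilon_n$ is a small dimensional constant. Write $\mathcal P=\operatorname{span}(1,G_1,\dots,G_n)$.

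If $W(v_*)\ne0$, define
$$L_he_j=h^jF^{(j)}(v_*)/j!,\qquad G(v)=L_h^{-1}\big(F(v_*+hv)-F(v_*)\big).\tag{4}$$
By Taylor's theorem, $G$ is normalized for small $h$. Also $\|L_h\|\le Ch$ and $\|L_h^{-1}\|\le Ch^{-n}$. These facts are uniform for $v_*$ in compact subsets of $\{W\ne0\}$.

**Lemma 6.** *Let $G$ be normalized and $P\in\mathcal P$. The following hold with constants depending only on $n$.*

(a) *For distinct $v_0,\dots,v_n\in[-1,1]$ and $v\in[-1,1]$,*
$$|P(v)|\le4\sum_i|P(v_i)|\prod_{j\ne i}\frac{|v-v_j|}{|v_i-v_j|}.$$

(b) *Let $I\subset[-1,1]$ be an interval and $\bar P=|I|^{-1}\int_I|P|$. The coefficients of $P$ and $\|P\|_{C^n([-1,1])}$ are at most $C|I|^{-n}\bar P$. Moreover $\sup_I|P'|\le C\bar P/|I|$.*

(c) *$G'$ satisfies (H1) on $[-1,1]$ with $\alpha=1/(n-1)$.*

*Proof.* Put $G_0=1$. The quotient of $\det(G_j(v_i))$ by the Vandermonde determinant is the determinant of the divided differences $G_j[v_0,\dots,v_i]$. It lies in $[1/2,2]$ if $\varepsilon_n$ is small. Cramer's rule gives (a).

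For (b), choose $n+1$ points of $I$, separated by $c|I|$, at which $|P|\le2\bar P$. By (a), $\sup_I|P|\le C\bar P$ and $\sup_{[-1,1]}|P|\le C|I|^{-n}\bar P$. The latter supremum controls the coefficients. Finally,
$$\sup_I|P'|\le C\big(|I|^{-1}\sup_I|P|+|I|^{n-1}\sup_I|P^{(n)}|\big).$$

For (c), suppose $|\xi\cdot G'|\le\varepsilon$ on a set of measure $\ell>0$. Choose $n$ points of this set separated by $c\ell$. The argument for (a), applied to $G'$, gives $|\xi|\le C\varepsilon\ell^{1-n}$. ∎

## 3. The dissipation profile on avoided levels

The point of the next lemma is that the error is small *relative to* the dissipation, however small the dissipation is.

**Lemma 7.** *There are $\kappa,\varepsilon_0\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $w$ be a bounded entropy solution in $B_6$ for a normalized flux $G$, with dissipation measures $\mu_v$. Let $0<\varepsilon<\varepsilon_0$, and let $I=[a,b]\subset[-1,1]$ satisfy*
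$$|I|\ge2\varepsilon^\kappa,\qquad|\{w\in I\}|\le\varepsilon.$$
*Let $\theta=\int_{-1}^1\mu_v(B_6)\,dv<\infty$ and $M(v)=\int\phi\,d\mu_v$, where $\phi\in C_c^\infty(B_2)$. Then there is $P\in\mathcal P$ with*
$$|M-P|\le C\|\nabla\phi\|_\infty\,\varepsilon^\kappa\theta\quad\text{on }[a+\varepsilon^\kappa,b-\varepsilon^\kappa].$$
*If $\theta\le\sqrt\varepsilon$, then $P$ can be taken constant.*

*Proof.* Let $D=\{w>b\}$. For $v\in I$ we have $\|1_{\{w>v\}}-1_D\|_1\le\varepsilon$. By (2), $M$ is within $C\|\nabla\phi\|_\infty\varepsilon$ of an element of $\mathcal P$ on $I$. This settles the case $\theta>\sqrt\varepsilon$, as we will have $\kappa<1/2$. The case $\theta=0$ is trivial. Assume now $0<\theta\le\sqrt\varepsilon$.

Let $s_0=s_0(n)$ be the exponent of Lemma 4 for normalized fluxes, and let $q=2n/(n-2s_0)>2$. Choose $p\in(0,1/3)$ with $(1-3p)q/2>1+p$. Set
$$\kappa_1=\frac{s_0}{8(n+1)},\qquad\kappa=\frac{p\kappa_1}{2(n+1)}.$$

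*Step 1: $w$ lies mostly on one side of $I$.* Apply Lemma 4 and (3) with $\chi=1$ on $B_5$ and a standard bump $\psi$ on $I$. The function $\bar\rho=\rho/\int\psi$ satisfies
$$\|\bar\rho\|_{H^{s_0}}\le C\varepsilon^{-2\kappa},\qquad\|\bar\rho-1_D\|_{L^1(B_5)}\le\varepsilon.$$
For a standard mollifier $\zeta_r$ with $r<1$, it follows that
$$\|1_D-1_D*\zeta_r\|_{L^1(B_4)}\le2\varepsilon+C\varepsilon^{-2\kappa}r^{s_0}.$$

Fix $x\in B_4$ and let $\xi=\nabla(1_D*\zeta_r)(x)$. By (2), for some constant $c$,
$$\mu_v*\zeta_r(x)=c+\xi\cdot G(v)+O(\varepsilon r^{-n-1})\qquad(v\in I).$$
The left side is nonnegative, and its integral over $I$ is at most $Cr^{-n}\theta$. Lemma 6(b) gives $|\xi|\le C\varepsilon^{1/2-(n+1)\kappa}r^{-n-1}$.

Take $r=\varepsilon^{1/(4(n+1))}$. For small $\varepsilon$, the two estimates show that $1_D$ is within $\varepsilon^{\kappa_1}$ of a constant in $L^1(B_4)$. Thus, with $e_*=3\varepsilon^{\kappa_1}$,
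$$|\{w>a\}\cap B_4|\le e_*\quad\text{or}\quad|\{w\le b\}\cap B_4|\le e_*.$$
We treat the first alternative. The second is identical, with $1_{\{w\le v\}}$ in place of $1_{\{w>v\}}$.

*Step 2: a De Giorgi iteration, in the spirit of [S].* Let $e\ge\theta$ be small, $2\le R\le4$ and $[c,c+e^p]\subset[-1,1]$. We claim that
$$|\{w>c\}\cap B_R|\le e\ \Longrightarrow\ |\{w>c+e^p\}\cap B_{R-e^p}|\le e^{1+p}.\tag{5}$$
Use (3) with $\chi\in C_c^\infty(B_R)$ equal to $1$ on $B_{R-e^p}$, and with $\psi\in C_c^\infty(c,c+e^p)$ satisfying $\int\psi\ge e^p/2$. Both cutoffs can be taken with derivatives $O(e^{-p})$. Lemma 4 and Sobolev's inequality give $\|\rho\|_q^2\le Ce^{1-p}$. On the set in the conclusion of (5) we have $\rho\ge e^p/2$. Its measure is therefore at most $(Ce^{1-3p})^{q/2}\le e^{1+p}$.

Let $N$ be the least integer with $e_0:=\theta^{(1+p)^{-N}}\ge e_*$. Since $\theta<e_*$, we have $N\ge1$ and $e_0\le e_*^{1/2}$. Apply (5) successively with $e_j=e_0^{(1+p)^j}$, $0\le j\le N$, starting from $c=a$ and $R=4$. The total shift in level and radius is
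$$\sum_je_j^p\le2e_*^{p/2}\le\varepsilon^\kappa.$$
Since $e_N=\theta$, we obtain
$$|\{w>a+\varepsilon^\kappa\}\cap B_2|\le\theta^{1+p}\le\varepsilon^\kappa\theta.$$
By (2), $|M'|\le C\|\nabla\phi\|_\infty\varepsilon^\kappa\theta$ on $[a+\varepsilon^\kappa,b]$. ∎

## 4. The supermartingale of profiles

Fix $v_*\in K$ with $W(v_*)\ne0$, and translate so that $v_*=0$ and $F(0)=0$. Let $L_h$ and $G$ be as in (4). Fix any $\beta\in(0,s/16]$ and define
$$\lambda=\frac s{8n},\qquad\gamma=\frac{\kappa\beta}3,\qquad\delta=\frac\gamma{10n},\qquad\tau=\frac{\lambda\delta}6,$$
$$t_0=h^{1/2},\qquad t_{k+1}=t_k^{1+\lambda},\qquad\eta_k=t_k^\gamma,\qquad\ell_k=t_k^\delta,\qquad T_k=\frac{t_k}hL_h.$$
Thus $\|T_k\|\le Ct_k$. We always take $h$ small. For fixed $c>0$, both $t_k^c$ and $t_k^{-c}\sum_{j>k}t_j^c$ tend to $0$ as $h\to0$, uniformly in $k$. We use this without further comment.

### Construction

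Let $\zeta$ be a smooth radial probability density, positive in $B_1$ and zero outside. Let $\mathbf P$ be the product of $\mu_0|_{B_3}$ and countably many copies of $\zeta\,dx$, with coordinates $Z,Y_0,Y_1,\dots$. It is a finite measure of mass at most $C$. We write $\mathbf E$ for its integral and use probabilistic language without normalizing the mass. Put
$$Z_k=Z+\sum_{j\ge k}T_jY_j,\qquad\mathcal F_k=\sigma(Z_0,\dots,Z_k).$$

The density of $Z_k-Z$ has the form $\varphi_k(y)=|\det T_k|^{-1}\phi_k(T_k^{-1}y)$. Here $\phi_k\in C_c^\infty(B_2)$ is even and $\|\phi_k\|_{C^1}\le\|\zeta\|_{C^1}$. Define
$$\varrho_k(z,v)=(\mu_{hv}|_{B_3})*\varphi_k(z),\qquad X_k(v)=\frac{\varrho_k(Z_k,v)}{\varrho_k(Z_k,0)}.$$
The variable $Z_k$ has density $\varrho_k(\cdot,0)$. Hence $X_k$ is defined a.e., $X_k(0)=1$, and for every Borel $H\ge0$,
$$\mathbf E\big[H(Z_k)/\varrho_k(Z_k,0)\big]\le\int H\,dz.\tag{6}$$

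Let $\zeta^{(k)}$ be the density of $T_kY_k$. The pair $(Z_k,Z_{k+1})$ is independent of $Y_0,\dots,Y_{k-1}$ and has density $\varrho_{k+1}(z',0)\zeta^{(k)}(z-z')$. Therefore
$$\mathbf E[X_{k+1}(v)\mid\mathcal F_k]\le\frac{\int\varrho_{k+1}(z',v)\,\zeta^{(k)}(Z_k-z')\,dz'}{\varrho_k(Z_k,0)}=X_k(v).$$
This remains true for an $\mathcal F_k$-measurable level. The maximal inequality for nonnegative supermartingales thus gives, for every $\mathcal F_k$-measurable $V$,
$$\mathbf P\Big(\sup_{l\ge k}X_l(V)>\Lambda X_k(V)\Big)\le C/\Lambda.\tag{7}$$

We work on the event $\mathcal U=\{Z_0\in B_2\}$, which contains $\{Z\in B_1\}$. On $\mathcal U$, all the ellipsoids $Z_k+T_kB_6$ lie in $B_3$. The functions
$$w_k(x)=h^{-1}u(Z_k+T_kx)$$
are entropy solutions in $B_6$ for the flux $G$, with dissipation measures
$$\mu^k_v(D)=(t_k/h)\,|\det T_k|^{-1}\mu_{hv}(Z_k+T_kD).$$
Set
$$M_k(v)=\int\phi_k\,d\mu_v^k=\frac{t_k}h\varrho_k(Z_k,v),\qquad\theta_k=\int_{-1}^1\mu_v^k(B_6)\,dv.$$
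Then $X_k=M_k/M_k(0)$, and this is a continuous function of $v$.

Define nested $\mathcal F_k$-measurable intervals $I_k=[a_k,b_k]$ as follows. Let $I_0=[-1,1]$. For $k\ge1$, let $I_k$ be the component containing $0$ of
$$\{v\in[a_{k-1}+2\eta_k,\ b_{k-1}-2\eta_k]:X_k(v)\ge\eta_k^2\}.$$
Put $I_k=\{0\}$ if there is no such component, and also off $\mathcal U$.

Say that a *right cut* occurs at step $k$ if $b_k<b_{k-1}-2\eta_k$. Define *left cuts* symmetrically. On the event constructed next, continuity gives $X_k=\eta_k^2$ at a cut endpoint.

**Proposition 8.** *There is an event $\mathcal G\subset\mathcal U$ with $\mathbf P(\mathcal U\setminus\mathcal G)\le Ch^{\tau/2}$ on which the following hold for all $k\ge1$.*

(i) *$[-\ell_k,\ell_k]\subset I_k$, and $|X_k-1|\le t_k^\tau$ on $[-\ell_k,\ell_k]$.*

(ii) *There is $P_k\in\mathcal P$ with $|P_k''|\le\eta_k^{-1/8}$ on $[-1,1]$ and*
$$|X_k-P_k|\le\eta_k^2\quad\text{on }I_k^*:=[a_{k-1}+\eta_k,\ b_{k-1}-\eta_k].$$

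(iii) *If a cut occurs at step $k$, then $\theta_k>t_k^{\beta/2}$.*

*The constants and the required smallness of $h$ are uniform for $v_*$ in compact subsets of $K\cap\{W\ne0\}$.*

*Proof.* Let $\varphi$ be the density of $3T_kY_k$. Then $\varphi_k\le C\varphi$ and $|\det T_k|^{-1}1_{T_kB_2}\le C\varphi$. By (6) and Lemma 5,
$$\mathbf E\Big[1_{\mathcal U}\int_{B_2}X_k(w_k(x))\,dx\Big]\le Ct_k^s.$$
By (6) and Fubini, $\mathbf E[1_{\mathcal U}\,\theta_k/M_k(0)]\le C$ and $\mathbf EX_k(v)\le C$. Since $Z_0$ has density $\varrho_0(\cdot,0)$, supported in $B_4$, we also have
$$\mathbf P\big(\varrho_0(Z_0,0)<h^{1/4}\big)\le Ch^{1/4}.$$

Let $J_k=[-\ell_{k-1}/2,\ell_{k-1}/2]$. By Markov's inequality, outside a subset of $\mathcal U$ of measure at most $Ch^{\tau/2}$ we have
$$M_0(0)\ge h^{-1/4},\qquad\int_{B_2}X_k(w_k)\,dx\le t_k^{s/2}\quad(k\ge0),\tag{8}$$
$$\theta_k\le t_k^{-\tau}M_k(0),\qquad\frac1{|J_k|}\int_{J_k}X_k\,dv\le t_k^{-\tau}\quad(k\ge1).\tag{9}$$
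These conditions define $\mathcal G$.

By (2), $|M_0'|\le C$ on $[-1,1]$. So $|X_0-1|\le Ch^{1/4}$ there. In particular $X_0\ge\eta_0^2$ on $I_0\supset[-\ell_0,\ell_0]$.

Suppose inductively that $X_{k-1}\ge\eta_{k-1}^2$ on $I_{k-1}\supset[-\ell_{k-1},\ell_{k-1}]$. By (8),
$$|\{w_{k-1}\in I_{k-1}\}\cap B_2|\le t_{k-1}^{s/2-2\gamma}\le t_{k-1}^{s/4}.$$
We have $w_k(x)=w_{k-1}(-Y_{k-1}+t_{k-1}^\lambda x)$, and this change of variables maps $B_6$ into $B_2$. Hence
$$|\{w_k\in I_{k-1}\}\cap B_6|\le t_{k-1}^{s/4-n\lambda}=t_{k-1}^{s/8}\le t_k^\beta.$$

Apply Lemma 7 with $\varepsilon=t_k^\beta$, so that $\varepsilon^\kappa=\eta_k^3$, and divide by $M_k(0)$. By (9), we obtain $P_k\in\mathcal P$ with
$$|X_k-P_k|\le C\eta_k^3t_k^{-\tau}\le\eta_k^2\quad\text{on }I_k^*\supset J_k.$$
Moreover, $P_k$ is constant if $\theta_k\le t_k^{\beta/2}$.

By (9), the mean of $|P_k|$ on $J_k$ is at most $2t_k^{-\tau}$. Lemma 6(b) gives $|P_k''|\le Ct_k^{-n\delta-\tau}\le\eta_k^{-1/8}$, which proves (ii).

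Since $\ell_k/\ell_{k-1}\le t_k^{3\tau}$, the same lemma gives, for $|v|\le\ell_k$,
$$|X_k(v)-1|\le2\eta_k^2+Ct_k^{-\tau}\ell_k/\ell_{k-1}\le t_k^\tau.$$
As $\ell_k+2\eta_k\le\ell_{k-1}$, this proves (i) and closes the induction.

At a cut endpoint $P_k\le2\eta_k^2$, whereas $P_k(0)\ge1-\eta_k^2$. So $P_k$ is not constant, which proves (iii). ∎

## 5. Concentration

Let $a_\infty=\lim a_k$ and $b_\infty=\lim b_k$. On $\mathcal G$,
$$a_\infty<b_\infty\quad\Longrightarrow\quad Z\in\mathcal J.\tag{10}$$
Indeed, for $v\in[a_\infty,b_\infty]$ we have $X_k(v)>0$ for all $k$, so $Z\in\operatorname{supp}\mu_{hv}$. On the other hand, $\mu_c$ vanishes on any ball where $u>c$ a.e. or $u<c$ a.e. Thus $u$ has essential oscillation at least $h(b_\infty-a_\infty)$ on every ball around $Z$. Silvestre's theorem gives (10).

If there is no right cut after step $k$, then on $\mathcal G$,
$$b_\infty\ge\ell_k-2\sum_{j>k}\eta_j>0.$$
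The same holds on the left. Consequently:
$$\text{on }\mathcal G\cap\{Z\notin\mathcal J\}\text{ there are infinitely many cuts on each side.}\tag{11}$$

### Proof of Theorem 2

Let
$$S_\beta=\Big\{z:\limsup_{r\to0}r^{1-n-\beta}\mu(B_r(z))=\infty\Big\}\supset\mathcal J.$$
The standard density theorem for Radon measures gives $\mathcal H^{n-1+\beta}(S_\beta)=0$.

On $\mathcal G$, at every cut we have
$$t_k^{\beta/2}<\theta_k\le C_h\,t_k^{1-n}\mu(B_{Ct_k}(Z)),$$
with $C_h$ independent of $k$. Together with (11), this shows that $Z\in S_\beta$ on $\mathcal G$. Hence $\mu_{v_*}(B_1\setminus S_\beta)\le Ch^{\tau/2}$.

Let $h\to0$, and then let $\beta\to0$ along a sequence. For every $v_*$ with $W(v_*)\ne0$, the measure $\mu_{v_*}$ is concentrated on $\bigcap_\beta S_\beta$. This set does not depend on $v_*$ and has dimension at most $n-1$. Integrate in $v_*$ using (H2). ∎

### Proof of Theorem 1

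Apply (7) with $\Lambda=\eta_k^{-1/8}$ to the four levels
$$a_k+\eta_k,\quad a_k+2\eta_k,\quad b_k-\eta_k,\quad b_k-2\eta_k.$$
We obtain $\mathcal G'\subset\mathcal G$ with $\mathbf P(\mathcal U\setminus\mathcal G')\le Ch^{\tau/2}$ on which
$$X_l(V)\le\eta_k^{-1/8}X_k(V)\tag{12}$$
for all $l\ge k\ge1$ and each of these four levels $V$. We show that $Z\in\mathcal J$ on $\mathcal G'$.

*Step 1: each cut leaves a persistent approximate double zero.* Suppose there is a right cut at step $k$. Then $[b_k-2\eta_k,b_k+\eta_k]\subset I_k^*$, so $P_k\ge-\eta_k^2$ on this interval. Also $P_k(b_k)\le2\eta_k^2$ and $|P_k''|\le\eta_k^{-1/8}$. Taylor's formula at $b_k\pm\eta_k$ gives $|P_k'(b_k)|\le4\eta_k^{7/8}$.

Therefore $X_k\le C\eta_k^{15/8}$ at the two points $b_k-\eta_k$ and $b_k-2\eta_k$. Call these points the *pair* of the cut. By (12),
$$X_l\le C\eta_k^{7/4}\quad\text{on the pair, for all }l\ge k.\tag{13}$$
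The same holds for a left cut, whose pair is $a_k+\eta_k,\ a_k+2\eta_k$. By Proposition 8(i), right pairs are positive and left pairs are negative.

*Step 2: later cuts are very short.* Suppose $Z\notin\mathcal J$, so that (11) applies. Let $k<l$ be consecutive right cuts, both later than the first left cut. We claim that
$$b_k-b_l\le\eta_k^{1/4}.\tag{14}$$

Let $j<l$ be the last left cut before step $l$. There is no right cut strictly between $k$ and $l$, so
$$b_{l-1}-\eta_l\ge b_k-2\sum_{i>k}\eta_i\ge b_k-\eta_k.$$
Likewise $a_{l-1}+\eta_l\le a_j+\eta_j$. Thus the left pair of step $j$ and the right pairs of steps $k$ and $l$ all lie in $I_l^*$. By (13) and Proposition 8(ii),
$$|P_l|\le C\eta_i^{7/4}\quad\text{on the pair of step }i,\qquad i=j,k,l.$$

Suppose (14) fails. Then the two right pairs are at distance at least $\eta_k^{1/4}/2$, and we have six distinct points. **Since $n+1\le6$**, we can apply Lemma 6(a) at $v=0$ with $n+1$ of them. For a node $x$ in the pair of step $i$, the factor $|x'|/|x-x'|$ contributed by another node $x'$ is at most:

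* $1$, if $x$ and $x'$ have opposite signs;
* $\eta_i^{-1}$, if they belong to the same pair;
* $2\eta_k^{-1/4}$, if they belong to different right pairs.

It follows that
$$|P_l(0)|\le C\big(\eta_j^{3/4}+\eta_k^{3/4}\eta_k^{-1/2}+\eta_l^{3/4}\eta_k^{-1/2}\big)\le C\eta_0^{1/4}.$$
For small $h$ this contradicts $P_l(0)\ge1-\eta_l^2$. This proves (14).

*Step 3: conclusion.* Sum (14) over the consecutive right cuts from step $k$ on. Since $\delta<\gamma/4$,
$$b_\infty\ge\ell_k-\sum_{i\ge k}\eta_i^{1/4}>0.$$
By (10), $Z\in\mathcal J$, a contradiction.

Hence $\mu_{v_*}(B_1\setminus\mathcal J)\le Ch^{\tau/2}$. Let $h\to0$ and integrate in $v_*$ using (H2). This gives $\mu(\Omega\setminus\mathcal J)=0$.

Finally, $\operatorname{div}q(u)=-\int\eta''(v)\mu_v\,dv$ is a measure concentrated on $\mathcal J$. As the divergence of a bounded field, it is absolutely continuous with respect to $\mathcal H^{n-1}$. The rectifiability and strong traces of [DOW] identify its density, by blow-up, as $(q(u^+)-q(u^-))\cdot\nu$. ∎

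## 6. Proof of Theorem 3

Now $W\ne0$ on $K$. By (4), Lemma 6(c) and a finite covering of $K$, (H1) holds with $\alpha=1/(n-1)$. Take $\beta=s/16$. All exponents of Section 4 then depend only on $n$, and Proposition 8 is uniform in $v_*\in K$. Put $c=\tau/(4(n+1))$, and fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$.

*Step 1: nearby levels have nearly the same dissipation.* We claim that for small $r$,
$$\|\Delta_r(\chi(\mu_v-\mu_{v_*}))\|_1\le Cr^c\qquad\text{if }v_*\in K,\ |v-v_*|\le r^{1/(n+1)}.\tag{15}$$

Use Section 4 with $h=r^{1/(2(n+1))}$. Let $k\ge1$ be the first index with $t_k\le r^2$. Then $t_k\ge r^4$, so $h\ell_k\ge hr^{4\delta}\ge r^{1/(n+1)}$. Thus $v=v_*+hv'$ with $|v'|\le\ell_k$.

Let $\sigma=\mu_{v_*}-\mu_v$. By Proposition 8(i),
$$\int_{B_1}(\sigma*\varphi_k)_+\,dz=\mathbf E\big[1_{\{Z_k\in B_1\}}(1-X_k(v'))_+\big]\le C(h^{\tau/2}+t_k^\tau)\le Cr^c.$$
By (2), $|\int\chi\,(\sigma*\varphi_k)\,dz|\le C|v-v_*|$. These two bounds give $\|\chi\,(\sigma*\varphi_k)\|_1\le Cr^c$.

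The kernel of $\Delta_r$ has gradient of $L^1$ norm $C/r$, and $\varphi_k$ is supported in $B_{Ct_k}$. Hence
$$\|\Delta_r(\chi\sigma-\chi\,(\sigma*\varphi_k))\|_1\le Ct_k/r\le Cr.$$
This proves (15).

*Step 2: averaging with this cancellation.* Let $g=\chi f$ and $H=r^{(1+c)/(n+1)}$. Fix $v_*\in K$, and let $L=L_H$ and $G$ be given by (4) with $H$ in place of $h$. For $|v|\le1$ put
$$g_v=g(\cdot,v_*+Hv),\qquad\sigma_v=\chi(\mu_{v_*+Hv}-\mu_{v_*}),\qquad N_v=(fA)(\cdot,v_*+Hv)\cdot\nabla\chi.$$
With $\omega=L^T\xi$, equation (1) becomes
$$i(\omega\cdot G'(v))\,\hat g_v=\partial_v\hat\sigma_v+H\hat N_v.$$

Fix a nonzero $\psi\in C_c^\infty(-1,1)$ with $\psi\ge0$, and define
$$Q(\omega)=\int\psi\,(\omega\cdot G')^2\,dv,\qquad b(\omega,v)=\frac{-i\,\psi(v)\,\omega\cdot G'(v)}{Q(\omega)}.$$
By Lemma 6(c), $Q(\omega)$ is comparable to $|\omega|^2$. Multiplying the equation by $b$ and integrating in $v$ gives
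$$\hat g_0=\int\frac{\psi\,(\omega\cdot G')^2}{Q(\omega)}(\hat g_0-\hat g_v)\,dv+\int\big(Hb\,\hat N_v-\partial_vb\,\hat\sigma_v\big)\,dv.$$
Applying $\Delta_r$, write this as $\Delta_rg_0=R_1+R_2$. By Plancherel,
$$\|R_1\|_2^2\le C\sup_{|v|\le1}\|g_0-g_v\|_2^2\le C\,|\{z\in B_1:|u(z)-v_*|\le H\}|.$$

On the frequency support of $\Delta_r$ we have $|\omega|\ge\Lambda:=H^n/(Cr)$. The symbols $b$ and $\partial_vb$ are smooth and homogeneous of degree $-1$ in $\omega$, with uniform bounds. Cut them off smoothly so that they vanish for $|\omega|\le\Lambda/2$ and are unchanged for $|\omega|\ge\Lambda$. By dyadic decomposition, their kernels then have $L^1$ norm at most $C/\Lambda$. This norm is invariant under the substitution $\omega=L^T\xi$. By (15) and $H\le r^c$,
$$\|R_2\|_1\le CrH^{-n}(H+r^c)\le Cr^{1+c}H^{-n}=CH.$$

Since $\|\Delta_rg_0\|_\infty\le C$, we get $\|\Delta_rg_0\|_2^2\le\|R_1\|_2^2+C\|R_2\|_1$, as in Lemma 4. Integrating over $v_*\in K$ gives
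$$\|\Delta_rg\|_{L^2(\mathbb R^n\times K)}^2\le CH=Cr^{s_*},\qquad s_*=\frac{1+c}{n+1}>\frac1{n+1}.$$
Summing over dyadic $r$,
$$\|g(\cdot+y,\cdot)-g\|_{L^2(\mathbb R^n\times K)}^2\le C|y|^{s_*}.$$
Finally,
$$\int_K|f(z+y,v)-f(z,v)|^2\,dv=|u(z+y)-u(z)|.$$
So $\|u(\cdot+y)-u\|_{L^1}\le C|y|^{s_*}$ on compact subsets of the interior of $\{\chi=1\}$. Thus $u\in B^{s_*}_{1,\infty,\rm loc}$, which proves the theorem. ∎

## References

References are cited from memory.

* [BM] S. Bianchini, E. Marconi, *On the structure of $L^\infty$-entropy solutions to scalar conservation laws in one space dimension*, Arch. Ration. Mech. Anal. 226 (2017).
* [DLM] R. DiPerna, P.-L. Lions, Y. Meyer, *$L^p$ regularity of velocity averages*, Ann. IHP Anal. Non Linéaire 8 (1991).
* [DOW] C. De Lellis, F. Otto, M. Westdickenberg, *Structure of entropy solutions for multi-dimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 170 (2003).
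* [DR] C. De Lellis, T. Rivière, *The rectifiability of entropy measures in one space dimension*, J. Math. Pures Appl. 82 (2003).
* [DW] C. De Lellis, M. Westdickenberg, *On the optimality of velocity averaging lemmas*, Ann. IHP Anal. Non Linéaire 20 (2003).
* [GL] B. Gess, X. Lamy, *Regularity of solutions to scalar conservation laws with a force*, Ann. IHP Anal. Non Linéaire 36 (2019).
* [J] P.-E. Jabin, *Some regularizing methods for transport equations and the regularity of solutions to scalar conservation laws*, Séminaire EDP, École Polytechnique (2008–2009).
* [LM] M. Lazar, D. Mitrović, *Velocity averaging – a general framework*, arXiv (2011).
* [LPT] P.-L. Lions, B. Perthame, E. Tadmor, *A kinetic formulation of multidimensional scalar conservation laws and related equations*, J. Amer. Math. Soc. 7 (1994).
* [P] B. Perthame, *Uniqueness and error estimates in first order quasilinear conservation laws via the kinetic entropy defect measure*, J. Math. Pures Appl. 77 (1998).
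* [S] L. Silvestre, *Oscillation properties of scalar conservation laws*, Comm. Pure Appl. Math. 72 (2019).
* [TT] E. Tadmor, T. Tao, *Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs*, Comm. Pure Appl. Math. 60 (2007).
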